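# A short uniform proof of the existence of Kirillov–Reshetikhin crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Kirillov–Reshetikhin module has a crystal pseudobase. For nonexceptional types this is the main theorem of Okado and Schilling. Our proof uses no character formula, no branching rule and no case analysis, and it also covers all exceptional types. We show that the invariant form is positive by deforming a spectral parameter. We then show that its limit at $q=0$ is connected by using the continuity of the $R$-matrix.

## 1. Introduction

Let $\mathfrak g$ be an affine Kac–Moody algebra. Hatayama et al. [HKOTY, HKOTT] conjectured that the Kirillov–Reshetikhin (KR) modules $W^{(r)}_s$ of $U'_q(\mathfrak g)$ have crystal bases.

**Theorem.** *For every affine type, every node $r\neq0$ and every $s\ge1$, the module $W^{(r)}_s$ has a crystal pseudobase $(L,B)$. The crystal $B^{r,s}=B/\{\pm1\}$ is connected.*

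A pseudobase is a crystal base up to signs; the definition is recalled in §2. Theorem 1.1 of Okado–Schilling [OS] says "crystal basis", and a pseudobase is what is meant and proved there (see [OS, §4]). We use the same notion and do not discuss removing the signs.

**Previous results.** Existence was known in the following cases:

- type $A_n^{(1)}$, and certain nodes in other types (Kang et al. [KMN2]);
- $s=1$ (Kashiwara [K]);
- type $D_n^{(1)}$ (Okado [O]), and then all nonexceptional types [OS];
- types $G_2^{(1)}$ and $D_4^{(3)}$ (Naoi [Nao]);
- multiplicity-free nodes (Biswal–Scrimshaw [BS]) and near adjoint nodes (Naoi–Scrimshaw [NS]).

The general statement is still described as conjectural in [JS] (August 2026).

The known proofs for general $s$ verify a criterion from [KMN2]. This requires the decomposition of $W_s^{(r)}$ under the finite-type subalgebra. In [OS] the decomposition comes from the Kirillov–Reshetikhin character theorem [Nak, H1, H2] and a type-by-type evaluation of the fermionic formula. One must then find a vector for each summand and estimate its norm and the norms of its images under the $e_i$. In [OS] and its erratum there are four families of such computations, each modelled on [O].

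**What is new.** We dispense with the criterion, the character theorem, the branching rules and the norm computations. Two short arguments replace them.

1. *Positivity* (§5). Write $W_s=W^{(r)}_s$. Positivity of the form on $W_s\otimes W_s$ survives a deformation of the spectral parameters, at the end of which $W_{s+1}\otimes W_{s-1}$ appears.
2. *Connectedness* (§6). A second component of $W_s$ at $q=0$ would make the limit of the $R$-matrix of $W_s\otimes W_s$ discontinuous at $z=1$.

The results on quantum affine algebras that we quote are (F1)–(F4) in §2. All four already underlie [OS], either directly or as preliminaries to the character theorem. No result of [OS] is used. To my knowledge, the theorem is new for the exceptional nodes not listed above, such as the trivalent node of $E_8^{(1)}$.

**Sources of ideas.** The first argument imitates the complementary-series induction for Speh representations of $GL_n$, as in the work of Tadić [T]. The second is inspired by the energy function of [KMN1] and the use of extremal vectors in [AK, K]. The final step, taking vectors of norm one in an integral lattice, follows [KMN2] and [L].

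## 2. Notation and quoted results

**The algebra.** We use the conventions of [Kac], except that we reverse the numbering of the nodes of $A_{2n}^{(2)}$. This does not change the set of KR modules, and it ensures that $\alpha_0$ always has coefficient $1$ in the null root $\delta$.

Put $q_i=q^{(\alpha_i,\alpha_i)/2}$, and choose $v=q^{1/d}$ so that each $q_i$ is an integral power of $v$. Put $K=\mathbb Q(v)$ and $\mathbb A=K\cap\mathbb Q[[v]]$. The $K$-algebra $U=U'_q(\mathfrak g)$ has generators $e_i,f_i,t_i^{\pm1}$ and coproduct
$$\Delta e_i=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad \Delta f_i=f_i\otimes1+t_i\otimes f_i,\qquad \Delta t_i=t_i\otimes t_i .$$
It has a $K$-linear anti-involution, compatible with $\Delta$, given by
$$e_i^*=q_i^{-1}t_i^{-1}f_i,\qquad f_i^*=q_i^{-1}t_ie_i,\qquad t_i^*=t_i .$$

**Scalars.** Let $F\supset K$ be the field of real Puiseux series in $q$. It is real closed, and $q$ is a positive infinitesimal. Its algebraic closure $\mathbf k=F(\sqrt{-1})$ has an absolute value $|a|=\sqrt{a\bar a}\in F$. Let $\mathcal O\subset\mathbf k$ be the ring of series without negative powers and $\mathfrak m$ its maximal ideal, so that $\mathcal O/\mathfrak m=\mathbb C$. As an abstract field $\mathbf k$ is isomorphic to $\mathbb C$, so results stated for generic complex $q$ apply over $\mathbf k$.

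**Modules.** Modules are finite-dimensional over $\mathbf k$ and of type 1. Their weights have level zero and are taken modulo $\delta$. Weights are ordered by the $\alpha_i$ with $i\ne0$. For $a\in\mathbf k^\times$, the twist $M(a)$ is $M$ with $e_0,f_0$ acting as $ae_0,a^{-1}f_0$.

Every module is spanned by vectors $f_i^{(j)}w$ with $e_iw=0$ and $0\le j\le\langle h_i,\operatorname{wt}w\rangle$. The Kashiwara operators $\tilde e_i$ and $\tilde f_i$ send such a vector to $f_i^{(j-1)}w$ and $f_i^{(j+1)}w$, where $f_i^{(-1)}=0$.

A *crystal pseudobase* of a module defined over $K$ is a pair $(L,B)$ such that:

- $L$ is a weight-graded $\mathbb A$-lattice in the $K$-form, stable under all $\tilde e_i,\tilde f_i$;
- $B=B'\sqcup(-B')$, where $B'$ is a $\mathbb Q$-basis of $L/vL$ consisting of weight vectors;
- $\tilde e_i$ and $\tilde f_i$ map $B$ to $B\cup\{0\}$, and $b'=\tilde f_ib\iff b=\tilde e_ib'$ for $b,b'\in B$.

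**Fundamental modules.** Fix $r\ne0$. Put $p_i=q_i$ in untwisted types and $p_i=q$ in twisted types, and write $p=p_r$. Let $V$ be Kashiwara's $r$-th fundamental module, with highest weight $\varpi$.

**(F1)** [K, §5]. The module $V$ is simple and defined over $K$. Its weights are $\le\varpi$ and lie in the convex hull of the Weyl orbit of $\varpi$. Each weight $\nu$ in this orbit has multiplicity one. By construction, $V$ is the universal module generated by vectors $u_\nu$ of these weights satisfying
$$e_iu_\nu=0,\qquad f_i^{(n)}u_\nu=u_{s_i\nu}\qquad\text{whenever } n=\langle h_i,\nu\rangle\ge0 .$$
It has a connected crystal base and a global basis. In the global basis, the generators act by matrices over $\mathbb Z[v^{\pm1}]$ (see also [L, Ch. 25]).

**(F2)** [K, Theorem 9.2]. For integers $k_1\ge\dots\ge k_m$, the module $V(p^{k_1})\otimes\dots\otimes V(p^{k_m})$ is generated by $u_\varpi^{\otimes m}$.

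The KR module $W_s=W_s^{(r)}$ is the composition factor of
$$T_s=V(p^{s-1})\otimes V(p^{s-3})\otimes\dots\otimes V(p^{1-s})$$
that contains the weight $s\varpi$. We let $W_0$ be the trivial module. In twisted types, twisting by $a$ multiplies the Drinfeld parameter at a node fixed by the diagram automorphism by $a^2$ or $a^3$. This is why $p=q$ gives the usual KR strings there.

**$q$-characters.** These are Laurent polynomials in variables $Y_{i,a}$, with $a\in\mathbf k^\times$. For a twisted type with diagram automorphism $\sigma$, we use the variables of the underlying simply-laced type with the identification $Y_{\sigma(i),a}=Y_{i,\omega a}$. Here $\omega$ is a root of unity of the same order as $\sigma$. In all cases the *size* $|a|$ of $Y_{i,a}$ is well defined.

**(F3)** [FR; H2 for twisted types]. The $q$-character has nonnegative coefficients, is additive in exact sequences, and is multiplicative on tensor products. A simple module is determined by its highest monomial. That monomial is *dominant*, meaning that it has no negative exponent.

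Rescale the parameters so that $V(a)$ has highest monomial $Y_{r,a}$. Then $W_s(a)$ has highest monomial $m_{s,a}=Y_{r,ap^{1-s}}Y_{r,ap^{3-s}}\cdots Y_{r,ap^{s-1}}$. By their definition, the root monomials have the form
$$A_{i,a}=Y_{i,ap_i}\cdot(\text{a Laurent monomial in variables of size}>|a|p_i).\tag{1}$$

**(F4)** Every monomial of $W_s(a)$ other than $m_{s,a}$ equals $m_{s,a}A_{r,ap^s}^{-1}$ times a possibly empty product of monomials $A_{i,b}^{-1}$.

This says that the first step down from the highest monomial is forced. It is the preliminary lemma, proved by reduction to rank one, from which Hernandez deduces that a KR module has only one dominant monomial. See [H1, §4], and [H2] for twisted types. We do not use the $T$-system or the $Q$-system.

## 3. Invariant forms

A pairing of two modules is *invariant* if $(gw,w')=(w,g^*w')$ for all $g\in U$. Distinct weight spaces are then orthogonal, and tensor products of invariant pairings are invariant.

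Suppose that $w,w'$ are weight vectors killed by $e_i$, and that $0\le j\le n=\langle h_i,\operatorname{wt}w\rangle$. The $U_q(\mathfrak{sl}_2)$ relations give
$$(f_i^{(j)}w,f_i^{(l)}w')=\delta_{jl}\;q_i^{j(n-j)}\begin{bmatrix}n\\ j\end{bmatrix}_{q_i}(w,w'),\qquad q_i^{j(n-j)}\begin{bmatrix}n\\ j\end{bmatrix}_{q_i}\in1+v\mathbb Z[v].\tag{2}$$

Let $M^\vee$ be the dual space of $M$, with the action that makes the canonical pairing invariant. Then
$$(M\otimes N)^\vee=M^\vee\otimes N^\vee,\qquad M(a)^\vee=M^\vee(a^{-1}).$$

Let $M$ be a tensor product of simple modules. Its highest weight space is spanned by a single *top vector* $u$. For $g\in U$, let $\varphi_M(g)u$ be the component of $gu$ in that weight space. The functional $\varphi_M$ depends only on the *top factor* of $M$, that is, the composition factor containing the highest weight.

Call $M$ *cyclic* if $u$ generates it. In that case the top factor is a quotient of $M$. Moreover, any invariant bilinear form on $M$, *normalized* by $(u,u)=1$, satisfies
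$$(gu,g'u)=\varphi_M(g^*g').\tag{3}$$
Such a form is therefore unique, and hence symmetric.

**Lemma 1.** *The module $V$ has a normalized invariant form, which is positive definite on its $K$-form.*

*Proof.* Let $u_\nu^\vee\in V^\vee$ be the weight vector dual to $u_\nu$. Suppose $n=\langle h_i,\nu\rangle\ge0$. Then $\nu+\alpha_i$ is longer than $\nu$, so it is not a weight, and $e_iu_\nu^\vee=0$. Formula (2) with $j=l=n$ gives $f_i^{(n)}u_\nu^\vee=u^\vee_{s_i\nu}$. By (F1) we obtain an isomorphism $V\to V^\vee$, and thus the form.

Take a crystal base $(L,B)$ of $V$ in which the top vector $u$ reduces to $\bar u\in B$. Multiply the form by a power of $v$ so that it is $\mathbb A$-valued on $L$ and has nonzero reduction $(\,,)_0$ on $L/vL$. By (2), $\tilde e_i$ and $\tilde f_i$ are adjoint for $(\,,)_0$.

Given $b,b'\in B$, choose a word $X$ in the Kashiwara operators with $Xb=\bar u$. Adjointness gives $(b,b')_0=(\bar u,Xb')_0=\delta_{bb'}(\bar u,\bar u)_0$. Hence $(\bar u,\bar u)_0\neq0$, and the power of $v$ was $1$. A lift of $B$ therefore has Gram matrix congruent to the identity modulo $v$. Such a matrix is positive definite. ∎

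Since $V^\vee\cong V$, the module $T_s^\vee$ is $T_s$ with its factors reversed. By (F3), $W_s^\vee\cong W_s$. Thus $W_s$ has a nondegenerate normalized invariant form. By (3) and $\varphi_{W_s}=\varphi_{T_s}$, this form is $K$-valued on $Uu$. Hence $Uu$ is a $K$-form of $W_s$. Positivity of the form refers to this $K$-form, or equivalently to its $F$-span.

## 4. Two simple tensor products

The next lemma is of a known kind (compare [Nak, H1, H2]). Part (a) uses the right-negativity argument of [FM].

**Lemma 2.** *Let $s,s'\ge1$.*

*(a) If $p^2<|a/b|\,p^{s-s'}<p^{-2}$, then $W_s(a)\otimes W_{s'}(b)$ is simple.*

*(b) $W_{s+1}\otimes W_{s-1}$ is simple.*

*Proof.* (a) The least sizes of variables in $m_{s,a}$ and $m_{s',b}$ are $\rho_1=|a|p^{s-1}$ and $\rho_2=|b|p^{s'-1}$. Put $m=m_{s,a}m_{s',b}$. By (F4), every non-highest monomial of the tensor product has the form $m\Pi$. Here $\Pi$ is a product of factors $A_{i,c}^{-1}$ that includes $A_{r,ap^s}^{-1}$ or $A_{r,bp^{s'}}^{-1}$.

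Let $\rho$ be the least value of $|c|p_i$ among these factors. By (1), some variable of size $\rho$ has negative exponent in $\Pi$. This variable does not occur in $m$, because
$$\rho\le p^2\max(\rho_1,\rho_2)<\min(\rho_1,\rho_2).$$
So $m$ is the only dominant monomial, and it occurs once. By (F3) there is only one composition factor.

(b) We may assume $s\ge2$. By (a), $N=W_s(p^{-1})\otimes W_{s-1}$ is simple. Let $T$ be the tensor product of all the factors of $T_s(p^{-1})$ and $T_{s-1}$, arranged with decreasing exponents. By (F2) and (F3), $T$ maps onto $N$.

The module $V(p^s)\otimes W_s(p^{-1})$ is a quotient of $T_{s+1}$, so it is cyclic and maps onto $W_{s+1}$. We obtain surjections
$$V(p^s)\otimes T\twoheadrightarrow V(p^s)\otimes W_s(p^{-1})\otimes W_{s-1}\twoheadrightarrow W_{s+1}\otimes W_{s-1}.$$
The first module is cyclic by (F2), so the last one is cyclic too.

The last module also has a nondegenerate invariant form. A proper submodule misses the highest weight, so it is orthogonal to the top vector. By cyclicity it is orthogonal to the whole module, and hence zero. ∎

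**The $R$-matrix.** Write $W=W_s$, and let $p^2<|z|<p^{-2}$. By Lemma 2(a) and (F3), there is a unique homomorphism
$$R(z):W(z)\otimes W\longrightarrow W\otimes W(z)$$
fixing $u\otimes u$. It is an isomorphism, and $R(1)=\mathrm{id}$.

Its matrix is the unique solution of a linear system with coefficients in $K[z^{\pm1}]$. By Cramer's rule, its entries are rational functions over $K$ with no pole in the annulus $p^2<|z|<p^{-2}$.

## 5. Positivity

**Proposition 3.** *The form on $W_s$ is positive definite for every $s$.*

*Proof.* The case $s=1$ is Lemma 1. Assume the claim for $W=W_s$, and put
$$M_x=W(x)\otimes W(x^{-1})\qquad(x\in F^\times).$$

For $p<x\le1$ this module is simple. Twisting $R(x^2)$ by $x^{-1}$ gives an isomorphism $M_x\to W(x^{-1})\otimes W(x)=M_x^\vee$. So the normalized form on $M_x$ is $(R(x^2)\xi,\eta)$, where $(\,,)$ is the product form on $W\otimes W$.

Its Gram matrix is symmetric and rational in $x$. It is regular and invertible on the interval $(p,1]\subset F$, and it is positive definite at $x=1$. It is therefore positive definite on the whole interval. Over $\mathbb R$ this implication is continuity of the signature. For fixed matrix size and degrees it is a first-order statement, so by Tarski's transfer principle it holds over the real closed field $F$.

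By (3), for every $g\in U$ we now have
$$\varphi_{M_x}(g^*g)\ge0\qquad(p<x\le1).$$
The left side is a Laurent polynomial in $x$, so the inequality also holds at $x=p$.

We have $m_{s,p}\,m_{s,p^{-1}}=m_{s+1,1}\,m_{s-1,1}$. By Lemma 2(b) and (F3), the top factor of $M_p$ is therefore $N=W_{s+1}\otimes W_{s-1}$. Hence $\varphi_N(g^*g)\ge0$ for all $g\in U$.

By (3), the product form on $N$ is positive semidefinite. It is nondegenerate, so it is positive definite. Restricting it to $W_{s+1}\otimes u$ completes the induction. ∎

## 6. The limit at $q=0$ is connected

Call a module *unitary* if it is equipped with a positive definite invariant Hermitian form $\langle\,,\rangle$. By Proposition 3, $W=W_s$ is unitary for the Hermitian extension of its form. Tensor products of unitary modules are unitary. Twists by $z\in S^1=\{z\in\mathbb C:|z|=1\}$ are also unitary, for the same form.

For a unitary module $M$, put
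$$\mathcal L(M)=\{w\in M:\langle w,w\rangle\in\mathcal O\},\qquad \overline M=\mathcal L(M)/\mathfrak m\mathcal L(M).$$
The lattice $\mathcal L(M)$ is the $\mathcal O$-span of any orthonormal basis. Hence $\overline M$ is a weight-graded complex Hilbert space of dimension $\dim M$, and $\overline{M\otimes N}=\overline M\otimes\overline N$.

Fix $i$, and let $w$ run through an orthonormal weight basis of $\ker e_i$. By (2), the nonzero vectors $f_i^{(j)}w$ form an $\mathcal O$-basis of $\mathcal L(M)$ that reduces to an orthonormal basis of $\overline M$. Thus $\tilde e_i$ and $\tilde f_i$ preserve $\mathcal L(M)$. *On $\overline M$ they are adjoint to each other and have norm at most $1$.*

Define $S_i(f_i^{(j)}w)=f_i^{(n-j)}w$, where $n=\langle h_i,\operatorname{wt}w\rangle$. This operator commutes with module homomorphisms and induces a unitary involution of $\overline M$. It maps $\overline M_\mu$ to $\overline M_{s_i\mu}$ by a power of $\tilde e_i$ or $\tilde f_i$. We need two rules.

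- **(S1)** Twisting by $z$ multiplies $S_0$ on weight $\mu$ by $z^{-\langle h_0,\mu\rangle}$. It does not change the other $S_i$.
- **(S2)** If weight vectors $y\in\overline M$ and $y'\in\overline N$ are killed by $\tilde e_i$, then $S_i(y\otimes y')=S_iy\otimes S_iy'$.

The first is immediate from the definition. For the second, lift $y,y'$ to weight vectors $w,w'$ of the lattices killed by $e_i$, with $h_i$-weights $n,n'$. The coproduct gives $f_i^{(n+n')}(w\otimes w')=f_i^{(n)}w\otimes f_i^{(n')}w'$.

**Lemma 4.** *For $z\in S^1$, the map $R(z)$ induces a map $\overline R(z):\overline{W(z)\otimes W}\to\overline{W\otimes W(z)}$ that intertwines the $S_i$. As an operator on $\overline W\otimes\overline W$, it depends continuously on $z$, and $\overline R(1)=\mathrm{id}$.*

*Proof.* Formula (3) also determines a normalized invariant Hermitian form on a cyclic module. Hence $R(z)$ is an isometry for $z\in S^1$, and it preserves the lattices. Only continuity remains to be proved.

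Consider a nonzero matrix entry of $R(z)$ in an orthonormal basis. It has no pole in $\mathcal O^\times$, since $\mathcal O^\times$ lies in the annulus of §4. We can therefore write it as $cP(z)/Q(z)$, where:

- $c\in\mathbf k$;
- $P\in\mathcal O[z]$ has nonzero reduction modulo $\mathfrak m$;
- $Q$ is a product of factors $z-a$ and $1-az$ with $a\in\mathfrak m$.

For all but finitely many $z\in S^1$, both $P(z)$ and $Q(z)$ are units. The entry lies in $\mathcal O$, so $c\in\mathcal O$. Since $Q$ reduces to a power of $z$, the entry reduces to a Laurent polynomial in $z$. ∎

**Proposition 5.** *Every nonzero weight-graded subspace $E\subset\overline W$ that is stable under all $\tilde e_i,\tilde f_i$ contains $\bar u$.*

*Proof.* Put $\lambda=s\varpi$. Choose a translation $\tau$ in the affine Weyl group, acting on level-zero weights by
$$\tau(\mu)=\mu-(\beta,\mu)\delta,$$
such that $(\beta,\alpha_i)>0$ for all $i\neq0$. Fix a reduced expression $\tau=s_{i_l}\cdots s_{i_1}$ and put $S=S_{i_l}\cdots S_{i_1}$. This unitary operator preserves each weight space, because $\tau$ is trivial modulo $\delta$.

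The roots $\gamma_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ are positive, and $\tau\gamma_j=\gamma_j-(\beta,\gamma_j)\delta$ is negative. Hence $(\beta,\gamma_j)>0$.

Choose a weight $\mu$ of $E$ with $(\beta,\mu)$ maximal, and an eigenvector $y\in E_\mu$ of $S$, say $Sy=\zeta y$. For each $j$,
$$\tilde e_{i_j}S_{i_{j-1}}\cdots S_{i_1}y=0.\tag{4}$$
Indeed, the weights of $E$ are Weyl invariant, so otherwise $\mu+\gamma_j$ would be a weight of $E$, contradicting maximality. The same argument applied to $\overline W$ gives (4) for $\bar u$. Also $S\bar u=\zeta'\bar u$ for some $\zeta'\in S^1$.

Put $n_j=\langle h_{i_j},s_{i_{j-1}}\cdots s_{i_1}\mu\rangle$. Lifting $\mu$ to an affine weight, we have
$$\sum_j n_j\alpha_{i_j}=\mu-\tau\mu=(\beta,\mu)\delta .$$
Comparing coefficients of $\alpha_0$ gives $\sum_{j:\,i_j=0}n_j=(\beta,\mu)$. The same identity holds with $\lambda$ in place of $\mu$.

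Now let $\xi=\bar u\otimes y$. By (4), we may apply (S2) at every step of $S$. Together with (S1), this gives
$$S\xi=\zeta\zeta'z^{-(\beta,\lambda)}\xi\quad\text{in }\overline{W(z)\otimes W},\qquad
S\xi=\zeta\zeta'z^{-(\beta,\mu)}\xi\quad\text{in }\overline{W\otimes W(z)}.$$
So in $\overline{W\otimes W(z)}$, the vectors $\overline R(z)\xi$ and $\xi$ are eigenvectors of the unitary operator $S$, with these two eigenvalues.

By Lemma 4 they are not orthogonal when $z$ is near $1$. The eigenvalues therefore agree for all such $z\in S^1$, which forces $(\beta,\lambda-\mu)=0$. Since $\mu\le\lambda$, we conclude that $\mu=\lambda$. Thus $\bar u\in E$. ∎

## 7. Proof of the Theorem

**Integrality.** Let $D=K\cap\mathbb Z((v))$. In this ring, $v$ and all nonzero quantum integers are units. Let $U_D$ be the $D$-subalgebra of $U$ generated by the $e_i,f_i,t_i^{\pm1}$. It is stable under $*$ and contains the divided powers.

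By (F1), $U_D$ acts on $T_s$ by matrices over $D$ in the tensor product of the global bases. Hence $\varphi_W(U_D)=\varphi_{T_s}(U_D)\subset D$. By (3), the form is $D$-valued on $\Lambda=U_Du\subset W$.

The weight-graded module $\Lambda$ is stable under the Kashiwara operators. To see this, write a weight vector $w\in\Lambda$ as $\sum_{j\le m}f_i^{(j)}w_j$, with $e_iw_j=0$ and $f_i^{(m)}w_m\ne0$. Then $e_i^{(m)}w$ is $w_m$ times a nonzero quantum binomial coefficient, which is a unit of $D$. So $w_m\in\Lambda$. Subtracting $f_i^{(m)}w_m$ and repeating shows that every $w_j$ occurring in the sum lies in $\Lambda$.

**The signed basis.** Let $B\subset\overline W$ be the set of nonzero vectors obtained from $\pm\bar u$ by applying Kashiwara operators. These vectors lift to $\Lambda\cap\mathcal L(W)$. Their inner products are constant terms of elements of $D\cap\mathcal O$, so they are integers. Their norms are at most $1$.

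Hence every $b\in B$ is a unit vector, and any two elements of $B$ are orthogonal or equal up to sign.

If $b\in B$ and $b'=\tilde f_ib\neq0$, then $\langle\tilde e_ib',b\rangle=\langle b',b'\rangle=1$, so $\tilde e_ib'=b$. The same argument applies with $\tilde e_i$ and $\tilde f_i$ exchanged.

The orthogonal complement of $B$ is weight-graded. By adjointness it is stable under the Kashiwara operators. It does not contain $\bar u$, so it is zero by Proposition 5. Therefore $B=B'\sqcup(-B')$ for an orthonormal basis $B'$ of $\overline W$.

**The lattice.** Lift $B'$ to weight vectors in $\Lambda\cap\mathcal L(W)$. The lifts form an $\mathcal O$-basis of $\mathcal L(W)$, and hence a $K$-basis of $Uu$. Their $\mathbb A$-span is
$$L=\mathcal L(W)\cap Uu .$$
This lattice is stable under the Kashiwara operators, and $B'$ is a $\mathbb Q$-basis of $L/vL$.

Thus $(L,B)$ is a crystal pseudobase of $W_s^{(r)}$. The crystal $B/\{\pm1\}$ is connected by construction. ∎
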